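\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\Len}{\mathscr L}
\newcommand{\Err}{\mathscr E}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Conf}{Conf}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The homogenization length of non-divergence form\\ equations in high contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}
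\maketitle

\begin{abstract}
We study the length scale at which uniformly elliptic equations in non-divergence form homogenize, as a function of the ellipticity ratio $\Lambda$.
For linear or fully nonlinear operators with a unit range of dependence, the worst-case length is $\exp(\Lambda^{d-1+o(1)})$ when $d\ge3$, and it is attained by linear periodic operators.
Hence the polynomial bound recently proved for equations in divergence form has no counterpart in these dimensions.
When $d=2$, the length is at most $\exp(C\log^2\Lambda)$.
\end{abstract}

\section{Introduction}

This paper concerns uniformly elliptic equations in non-divergence form in random environments with a unit range of dependence. We ask how large a domain must be, in terms of the ellipticity ratio $\Lambda$, before the effective equation describes the solutions to a given accuracy.

The homogenization of these equations is well understood when $\Lambda$ is held fixed; see \cite{PV,CSW,CS,AS}. For equations in divergence form, Armstrong and Kuusi \cite{AK} conjectured that a length polynomial in $\Lambda$ always suffices, and this was recently proved by Armstrong, Kuusi and Loher \cite{AKL}. To our knowledge, the corresponding question in non-divergence form has remained open, even for linear equations. We show that for $d\ge3$ the worst-case length is exponential in a power of $\Lambda$, and we identify the power.

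\subsection{Settings}

Let $d\ge2$, and let $\mathbb S^d$ be the space of real symmetric $d\times d$ matrices with the operator norm. We write $\B_r(x)$ for the open ball with center $x$ and radius $r$, and $\B_r:=\B_r(0)$. An \emph{environment} is a function $F:\mathbb S^d\times\R^d\to\R$, chosen according to a probability measure $\mathbb P$. The linear case is $F(M,x)=\tr(a(x)M)$. We denote the effective operator by $\bar F$; see Theorem~\ref{thm:AS}.

For $R\ge1$, let $\mathcal T_R$ be the set of $\varphi\in C^2(\bar\B_R)$ such that $|D^2\varphi|\le1$ and $D^2\varphi$ is Lipschitz with constant $1/R$. For $\varphi\in\mathcal T_R$, let $u_\varphi$ be the viscosity solution of
\begin{equation}\label{eq:dirichlet}
\left\{\begin{array}{ll}
F(D^2u_\varphi,x)=\bar F(D^2\varphi)&\text{in }\B_R,\\
u_\varphi=\varphi&\text{on }\partial\B_R.
\end{array}\right.
\end{equation}
The homogenized version of this problem is solved by $\varphi$ itself. The relative homogenization error at scale $R$ is therefore
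\[
\Err(R):=R^{-2}\sup_{\varphi\in\mathcal T_R}\,\max_{\bar\B_R}|u_\varphi-\varphi|.
\]

\begin{definition}
For $\Lambda\ge2$ and $\delta\in(0,\frac1{10}]$, the \emph{homogenization length} $\Len(d,\Lambda,\delta)$ is the infimum of all $L\ge1$ such that every law $\mathbb P$ satisfying (A1)--(A3) below obeys
\[
\mathbb P[\Err(R)>\delta]\le\exp\bigl(-(R/L)^d\bigr)\qquad\text{for all }R\ge L.
\]
\end{definition}

\subsection{Main assumptions and some notations}

We work under the following assumptions.
\begin{enumerate}[({A}1)]
\item $F(0,x)=0$, and $\tr N\le F(M+N,x)-F(M,x)\le\Lambda\tr N$ whenever $N\ge0$.
\item $|F(M,x)-F(M,x')|\le C_F(1+|M|)|x-x'|$ for some $C_F<\infty$.
\item $\mathbb P$ is invariant under translations by $\Z^d$, and the restrictions of $F$ to two sets at distance at least $1$ are independent.
\end{enumerate}
Assumption (A2) ensures the comparison principle \cite{CIL}; none of our bounds depends on $C_F$. A deterministic $\Z^d$-periodic environment satisfies (A3).

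Differential inequalities are understood in the viscosity sense. The Pucci operators $\M^-(N)$ and $\M^+(N)$ are the minimum and the maximum of $\tr(aN)$ over $I\le a\le\Lambda I$. Positive constants $c,C$ may vary between occurrences. Unless we say otherwise, they depend only on $d$. In particular, they never depend on $\Lambda$.

\subsection{Earlier results in the literature}

Qualitative homogenization goes back to \cite{PV} for linear equations and to \cite{CSW} for nonlinear ones. A first rate for nonlinear equations was obtained in \cite{CS}, and the following algebraic rate in \cite[Theorem 1.1]{AS}.

\begin{thmx}\label{thm:AS}
Assume {\rm(A1)--(A3)}. There is a deterministic operator $\bar F=\bar F(M)$ satisfying {\rm(A1)} with the following property. For each $p<d$ there are $\alpha,C>0$, depending on $(d,\Lambda,p)$, such that for $|M|\le1$, $\varphi(x)=\frac12x\cdot Mx$ and $R\ge1$,
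\[
\mathbb P\Bigl[R^{-2}\max_{\bar\B_R}|u_\varphi-\varphi|\ge CR^{-\alpha}\Bigr]\le C\exp(-R^p).
\]
\end{thmx}

The dependence of $\alpha$ and $C$ on $\Lambda$ is not quantified in \cite{AS}. We only use the existence of $\bar F$ and the convergence in probability.

In divergence form, the bound $\exp(C\log^2\Lambda)$ on the homogenization length was proved in \cite{AK}. It was improved in \cite{AKL} as follows.

\begin{thmx}\label{thm:AKL}
Let $a$ be a $\Z^d$-stationary field of symmetric matrices with a unit range of dependence and $I\le a\le\Lambda I$. For each $\delta>0$ there are $C=C(d,\delta)$ and a random variable $\mathcal X$, with $\mathbb P[\mathcal X\ge C\Lambda^Ct]\le\exp(-t^d)$ for $t\ge1$, such that the following holds. The Dirichlet problem for $\nabla\cdot a\nabla$ has relative $L^2$ homogenization error at most $\delta$ in the centered ellipsoids of radius $r\ge\mathcal X$ adapted to the effective matrix.
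\end{thmx}

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $\delta\in(0,\frac1{10}]$.
\begin{enumerate}[(i)]
\item Let $d\ge3$ and $\varepsilon>0$. For all $\Lambda\ge\Lambda_0(d,\varepsilon)$,
\[
\exp\bigl(\Lambda^{d-1-\varepsilon}\bigr)\le\Len(d,\Lambda,\delta)\le\exp\bigl(C(d,\delta)\,\Lambda^{d-1}\log\Lambda\bigr).
\]
The lower bound is realized by a linear operator with diagonal, Lipschitz, $\Z^d$-periodic coefficients, and by the function $\varphi(x)=-\frac12|x|^2$.
\item When $d=2$, we have $\Len(2,\Lambda,\delta)\le\exp(C(\delta)\log^2\Lambda)$ for all $\Lambda\ge2$.
\end{enumerate}
\end{theorem}

In particular, $\log\log\Len/\log\Lambda$ tends to $d-1$ when $d\ge3$.

For the upper bounds we follow the strategy of Caffarelli and Souganidis \cite{CS}, who showed that a product of two quantities attached to the contact sets of obstacle problems decreases across scales. We obtain the decrease from a separation of the two contact sets (Lemma~\ref{lem:separation}). This avoids the Krylov--Safonov H\"older exponent, whose use would cost a second exponential. The power $d-1$ comes from a growth lemma based on sliding paraboloids \cite{Sav} and on Mooney's way of avoiding localization \cite{Moo}.

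The main contribution is the lower bound. We construct two periodic operators whose invariant densities overlap by only $\exp(-\Lambda^{d-1-o(1)})$, and we merge them into one operator. Its diffusion has two phases, which it takes exponentially long to mix. The construction uses about $\Lambda^{d-1}$ scales. One of its operations is lamination, a classical source of counterexamples; see \cite{CFM}, and \cite{LST,CTW} for recent applications to non-divergence form equations, where Hessians are laminated. We laminate solutions of the adjoint equation instead, and combine this with exponential confinement to networks of tubes. A two-well mechanism was used by Guerra \cite{Gue} to obtain exponentially small H\"older exponents in divergence form.

\begin{remark}
We measure errors in the uniform norm, as in Theorem~\ref{thm:AS}. In our example the error is also at least $\Lambda^{-C}$ in the averaged $L^1$ sense; see Remark~\ref{rem:L1}. We do not determine the factor $\Lambda^{o(1)}$ in $\log\Len$, and we do not know whether $\Len(2,\Lambda,\delta)$ is polynomial in $\Lambda$.
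\end{remark}

\section{Preliminaries}

\subsection{The ABP estimate and a growth lemma}

Let $w\in C(\bar\B_R)$ satisfy $\M^-(D^2w)\le C_0$ in $\B_R$ and $w\ge0$ on $\partial\B_R$. Let $\Gamma$ be the set of points of $\B_R$ at which $w$ is touched from below, in all of $\B_R$, by an affine function. The ABP estimate \cite[Theorem 3.2]{CC} gives
\begin{equation}\label{eq:ABP}
-\min w\le CC_0R\,|\Gamma|^{1/d}.
\end{equation}
Here $C$ does not depend on $\Lambda$, because at almost every contact point the Hessian of the convex envelope is nonnegative with trace at most $C_0$.

\begin{lemma}\label{lem:growth}
Let $d\ge3$. Suppose that $U\in C(\B_6)$, $U\ge0$, $U(0)=0$ and $\M^-(D^2U)\le1$. Then
\[
|\{U>K_0\}\cap\B_1|\le2^{-d-2}|\B_1|,\qquad K_0:=\exp(C\Lambda^{d-1}).
\]
\end{lemma}

\begin{proof}
By inf-convolution, we may assume that $U$ is semiconcave and satisfies the hypotheses in a neighborhood of $\bar\B_5$. Let $\rho\in(0,\frac18)$, $p:=d\Lambda$ and $T:=15(2/\rho)^p$.

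{\bf Step 1.} Every ball $\bar\B_\rho(z)$ with $|z|\le2$ contains a point where $U\le T$. Otherwise, compare $U$ in $\B_3(z)\setminus\bar\B_\rho(z)$ with
\[
\phi(x):=T\rho^p\bigl(|x-z|^{-p}-3^{-p}\bigr)+\tfrac1d\bigl(|x-z|^2-9\bigr),
\]
which satisfies $\M^-(D^2\phi)\ge2$. This gives $U(0)\ge5-9/d>0$, a contradiction.

{\bf Step 2.} Let $a\ge a_0:=2T/\rho^2$. Call $y$ an $a$-contact point with vertex $v$ if it minimizes $U+\frac a2|\cdot-v|^2$ over $\bar\B_2$. Let $\Gamma_a$ be the set of these points, and note that $\Gamma_a\subset\Gamma_{2a}$. By Step 1,
\begin{equation}\label{eq:near}
|v|\le\tfrac32\quad\Longrightarrow\quad|y-v|\le2\rho\ \text{ and }\ U(y)\le a.
\end{equation}
Write $x\sim v$ if $av$ is a subgradient at $x$ of the convex envelope of $U+\frac a2|\cdot|^2$ in $\bar\B_2$. This relation is monotone, and it holds between every $a$-contact point and its vertex.

If $x\in\B_1$ and $x\sim v$, then $|v-x|\le3\rho$. Indeed, otherwise put $\tilde v:=x+3\rho\frac{v-x}{|v-x|}$ and let $\tilde y$ be an $a$-contact point with vertex $\tilde v$. Then \eqref{eq:near} gives $(v-\tilde v)\cdot(x-\tilde y)<0$, contrary to monotonicity. In particular, $U\le a$ on $\Gamma_a\cap\B_1$.

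{\bf Step 3.} Let $x\in\B_1\setminus\Gamma_a$, $x\sim v$ and $v':=\frac12(x+v)$. Let $y$ be a $2a$-contact point with vertex $v'$. Then $|y-x|\le4\rho$, and $U$ is differentiable at $y$ with $\nabla U(y)=2a(v'-y)$.

We claim that $y\notin\Gamma_a$. If $y$ were an $a$-contact point, its vertex would be $v_y=2v'-y$, so that $v-v_y=y-x$. Monotonicity would then force $x=y$, which is impossible.

By monotonicity, $x$ is a $2$-Lipschitz function of $v'$. So the vertices $v'$ form a set of measure at least $2^{-d}|\B_1\setminus\Gamma_a|$. On the interior contact points, the map $y\mapsto y+\nabla U(y)/(2a)$ is Lipschitz. Its Jacobian is at most $C\Lambda^{d-1}$: almost everywhere on this set we have $-2aI\le D^2U\le C\Lambda aI$, and the least eigenvalue of $D^2U$ is at most $1$. The area formula gives
\[
|\B_1\setminus\Gamma_{2a}|\le(1-c\Lambda^{1-d})\,|\B_1\setminus\Gamma_a|+C\rho,
\]
where the last term accounts for $\B_{1+4\rho}\setminus\B_1$.

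Choose $\rho=c'\Lambda^{1-d}$ with $c'$ small, and iterate $C\Lambda^{d-1}$ times from $a_0$. The lemma follows because $\log a_0\le C\Lambda\log\Lambda\le C\Lambda^{d-1}$.
\end{proof}

\subsection{Separation of contact points}

\begin{definition}
Fix $M\in\mathbb S^d$ with $|M|\le1$. A point $x_0$ is \emph{$(r,t)$-low} if there is a continuous $U\ge0$ with $U(x_0)=0$ and $F(M+D^2U,x)\le t$ in $\B_r(x_0)$. It is \emph{$(r,t)$-high} if there is a continuous $V\le0$ with $V(x_0)=0$ and $F(M+D^2V,x)\ge t$ in $\B_r(x_0)$.
\end{definition}

Equivalently, the solution of the corresponding obstacle problem in $\B_r(x_0)$ vanishes at $x_0$. Thus both properties are measurable and depend only on $F$ in $\B_r(x_0)$. Both sets of points decrease as $r$ increases.

\begin{lemma}\label{lem:separation}
Let $\delta\in(0,\frac12]$ and $t,t+\delta\in[-2d\Lambda,2d\Lambda]$. If $x_1$ is $(R,t)$-low and $x_2$ is $(R,t+\delta)$-high, then $|x_1-x_2|\ge R/K$, where
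\[
K:=\left\{\begin{array}{ll}
(\Lambda/\delta)^C&\text{if }d=2,\\
\delta^{-1/2}\exp(C\Lambda^{d-1})&\text{if }d\ge3.
\end{array}\right.
\]
\end{lemma}

\begin{proof}
Suppose that $|x_1-x_2|<\rho:=R/K$, where $K\ge12$. Let $U,V$ be as in the definition, and put $C_0:=3d\Lambda$.

{\bf Step 1.} For $z\in\B_\rho(x_1)$, the function $V-\frac{\delta}{2d\Lambda}|\cdot-z|^2$ is a subsolution at level $t$ in $\B_{R/2}(z)$. Comparison with $U$ gives
\begin{equation}\label{eq:gap}
U(z)-V(z)\ge\frac{\delta R^2}{8d\Lambda}.
\end{equation}
This uses only the differential inequalities and the signs of $U$ and $V$.

{\bf Step 2.} Let $d\ge3$. Both $U$ and $-V$ satisfy $\M^-(D^2\cdot)\le C_0$. Apply Lemma~\ref{lem:growth}, rescaled to $\B_{2\rho}(x_1)$ and to $\B_{2\rho}(x_2)$. The two exceptional sets together have measure at most $\frac12|\B_\rho|$. Hence some $z\in\B_\rho(x_1)$ satisfies $U(z)-V(z)\le8C_0K_0\rho^2$. This contradicts \eqref{eq:gap} for the stated $K$.

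{\bf Step 3.} Let $d=2$. For $n\ge1$, let $p_n(s):=\max\{-2C_0,\min\{0,ns\}\}$, and solve
\[
F(M+D^2W,x)=t+p_n(W)\ \text{ in }\B_R(x_1),\qquad W=0\ \text{ on }\partial\B_R(x_1).
\]
By comparison, $W\le U$ and $|W|\le C\Lambda R^2$. Testing at a negative minimum gives $W\ge-C_0/n$. So \eqref{eq:gap} applies with $W+C_0/n$ in place of $U$. Taking $z=x_2$ and using $W(x_1)\le0$, we get
\begin{equation}\label{eq:gap2}
W(x_2)-W(x_1)\ge\frac{\delta R^2}{16\Lambda}-\frac{C_0}n.
\end{equation}

Rescale $\B_R(x_1)$ to $\B_1$ and divide $W$ by $R^2$. The function $W$ is $C^2$ in the interior, by \cite{Nir} and \cite[Theorem 8.1]{CC}. It satisfies $\tr(aD^2W)=f$ for some $I\le a(x)\le\Lambda I$ and $|f|\le C\Lambda$. Squaring this identity in an eigenbasis of $D^2W$ gives Bernstein's inequality
\[
|D^2W|^2\le\Lambda\bigl(f^2-2\det D^2W\bigr).
\]
Let $\zeta$ be a cutoff function for $\B_{1/2}$ in $\B_1$, and put $I_2:=\int\zeta^4|D^2W|^2$ and $I_1:=\int\zeta^2|\nabla W|^2$. The determinant is a divergence, so integration by parts gives
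\[
I_2\le C\Lambda^3+C\Lambda(I_1I_2)^{1/2},\qquad I_1\le C\Lambda I_2^{1/2}+C\Lambda^2.
\]
Thus $I_2\le C\Lambda^6$. By the Sobolev embedding, in the original variables, $|W(x_2)-W(x_1)|\le C\Lambda^3K^{-1/2}R^2$. For large $n$, this contradicts \eqref{eq:gap2}.
\end{proof}

\section{Bounding $\Len$ from above}

In this section, we show that low points below the effective level become rare at an explicit scale, and we deduce the upper bounds.

\begin{proposition}\label{prop:upper}
For $\Lambda\ge2$ and $\delta\in(0,\frac1{10}]$, we have
\[
\log\Len(d,\Lambda,\delta)\le C\log(\Lambda/\delta)\,\log(K\Lambda/\delta),
\]
where $K$ is the constant of Lemma~\ref{lem:separation} for the gap $\delta/2$.
\end{proposition}

\begin{proof}
Fix $|M|\le1$. Let $\alpha(r)$ be the expected measure of the set of $(r,\bar F(M)-\delta)$-low points in $[0,1)^d$. Let $\alpha^*(r)$ be the same quantity for the $(r,\bar F(M)-\frac\delta2)$-high points.

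{\bf Step 1.} We claim that $\alpha^*(r)\ge\zeta_0:=c(\delta/\Lambda^2)^d$ for every $r$. Let $\varphi(x)=\frac12x\cdot Mx$ and
\[
w:=u_\varphi-\varphi+\frac\delta{4d\Lambda}(R^2-|x|^2).
\]
Then $F(M+D^2w,x)\ge\bar F(M)-\frac\delta2$ in $\B_R$, and $w=0$ on $\partial\B_R$. By Theorem~\ref{thm:AS}, $\max w\ge\delta R^2/(8d\Lambda)$ with probability tending to one. On this event, \eqref{eq:ABP} applied to $-w$ gives a contact set of measure at least $c(\delta/\Lambda^2)^dR^d$. Every contact point in $\B_{R-r}$ is high. Taking expectations and letting $R\to\infty$ proves the claim.

{\bf Step 2.} Let $0<\zeta\le\zeta_0$. We claim that
\begin{equation}\label{eq:rare}
\alpha(r)\le\zeta\qquad\text{for }r\ge(CK/\zeta)^{C\log(1/\zeta)}.
\end{equation}
Let $r\ge1$, let $\ell\ge r$ be an integer, and put $Q:=[0,\ell)^d$ and $R:=2\sqrt dK\ell$. Let $p$ and $p^*$ be the probabilities that $Q$ contains a low point and a high point, respectively, for the radius $R$. Lemma~\ref{lem:separation} gives $p+p^*\le1$.

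By (A3), the fraction of $Q$ occupied by low points for the radius $r$ has mean $\alpha(r)$ and variance at most $C(r/\ell)^d$. A low point for the radius $R$ is also low for the radius $r$. The same is true of high points, and hence
\[
\alpha(R)\le p\,\alpha(r)+C(r/\ell)^{d/2},\qquad\alpha^*(R)\le p^*\alpha^*(r)+C(r/\ell)^{d/2}.
\]
Take $\ell=\lceil Cr/\zeta\rceil$, so that the error terms are at most $\zeta/4$. If $\alpha(r)\ge\zeta$, then by Step 1,
\[
\frac{\alpha(R)}{\alpha(r)}+\frac{\alpha^*(R)}{\alpha^*(r)}\le\frac32,\qquad\text{so that}\qquad\alpha(R)\alpha^*(R)\le\tfrac9{16}\,\alpha(r)\alpha^*(r).
\]
Starting from $r=1$, this can be repeated at most $C\log(1/\zeta)$ times before $\alpha$ falls below $\zeta$. This proves \eqref{eq:rare}.

{\bf Step 3.} Let $\mathcal N$ be a $\frac\delta{8d\Lambda}$-net of $\{|M|\le1\}$ with at most $(C\Lambda/\delta)^{d^2}$ elements. Let $S$ be the union over $M\in\mathcal N$ of the sets of $(r,\bar F(M)-\delta)$-low points. Let $R\ge r(\Lambda/\delta)^C$.

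Suppose that $\min(u_\varphi-\varphi)<-\delta R^2$ for some $\varphi\in\mathcal T_R$. The function $w:=u_\varphi-\varphi+\frac\delta2(R^2-|x|^2)$ vanishes on $\partial\B_R$, has minimum below $-\frac\delta2R^2$, and satisfies
\[
F(D^2\varphi+D^2w,x)\le\bar F(D^2\varphi)-d\delta.
\]
By \eqref{eq:ABP}, its contact set has measure at least $c_1R^d$, where $c_1:=c(\delta/\Lambda)^d$.

On each ball $\B_r(x)\subset\B_R$, some $M\in\mathcal N$ satisfies $|D^2\varphi-M|\le\frac\delta{4d\Lambda}$. On that ball, $F(M+D^2w,\cdot)\le\bar F(M)-\delta$. Thus every contact point in $\B_{R-r}$ belongs to $S$, and
\begin{equation}\label{eq:many}
|S\cap\B_R|\ge\tfrac12c_1R^d.
\end{equation}

{\bf Step 4.} Choose $\zeta=(\delta/\Lambda)^C$, and choose $r$ as in \eqref{eq:rare}, so that $\mathbb E|S\cap\B_R|\le\frac14c_1R^d$. The measures of $S$ in the unit lattice cubes split into at most $Cr^d$ families of independent variables. By Hoeffding's inequality, \eqref{eq:many} has probability at most $\exp(-cc_1^2(R/r)^d)$.

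The same argument for the operator $-F(-M,x)$ controls $\max(u_\varphi-\varphi)$. Therefore $\Len\le r(\Lambda/\delta)^C$, which is the desired bound.
\end{proof}

\section{Refining solutions of the adjoint equation}

From now on, $d\ge3$ and $\eta\in(0,\frac1{100d})$ are fixed. Constants may depend on $\eta$, and $\Lambda$ is large in terms of $d$ and $\eta$. We set
\[
h:=\Lambda^\eta,\qquad H:=h^5,\qquad\vartheta:=\exp(-\Lambda^d).
\]
We identify diagonal matrices with vectors $A\in\R^d$, and we write
\[
|A|:=\sum_i|A_i|,\qquad\K(D):=\bigl\{A\in[0,\infty)^d:\max_iA_i\le D\min_iA_i\bigr\},\qquad\D A:=\sum_i\partial_i^2A_i.
\]
Each $\K(D)$ is a convex cone. For a positive field $A$, the equation $\D A=0$ says that $|A|$ is an invariant density for the operator with coefficient matrix $A/|A|$.

Let $\T^d:=\R^d/\Z^d$, and let $\langle\cdot\rangle$ denote the mean over $\T^d$. Let $\|s\|$ be the distance from $s$ to $\Z$. For $y\in\T^d$, let $[y]$ be the second largest of $\|y_1\|,\dots,\|y_d\|$. Since $d\ge3$, the second smallest of these numbers is at most $[y]$. Hence
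\begin{equation}\label{eq:dual}
[y]+[y-y_*]\ge\tfrac12,\qquad y_*:=(\tfrac12,\dots,\tfrac12).
\end{equation}

\subsection{Layering and confinement}

We use two ways of replacing a constant vector by a periodic field with the same mean.

\begin{definition}
A \emph{layering} of a vector $B\ge0$ is a Lipschitz map $G:\T^d\to[0,\infty)^d$ such that each $G_i$ is even in every variable, is independent of $y_i$, and has mean $B_i$.
\end{definition}

The second operation concentrates the field near the edges of the lattice. Let $\theta\in\{h,H\}$, let $T(s):=(1-|s|)_+$, and put
\[
\kappa(s):=\frac{\theta}{\pi\cosh(\theta s)},\quad\kappa_1(s):=\theta\,T(\theta s),\quad\mathsf k(y):=\prod_j\kappa(y_j),\quad\mathsf k_1(y):=\prod_j\kappa_1(y_j).
\]
Let $\mu_i$ and $\nu_i$ be the measures on the $i$-th coordinate axis with densities $T$ and $T^3/6$. Write $\Delta_if:=f(\cdot+e_i)+f(\cdot-e_i)-2f$, and let $\delta_0$ be the Dirac mass at the origin. Then
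\[
\partial_i^2\mu_i=\Delta_i\delta_0,\qquad\partial_i^2\nu_i=\mu_i-\delta_0.
\]
Set $m_i:=\mu_i*\mathsf k$ and $m:=\sum_im_i$, and define
\[
\mathsf P:=\sum_im_ie_i+c_0\theta^{-2}\sum_{i\ne j}\Bigl((m_i-\mathsf k)\,e_j-\partial_j^2(\nu_i*\mathsf k)\,e_i\Bigr).
\]
Each term of the second sum has integral zero and is annihilated by $\D$. Thus
\begin{equation}\label{eq:P}
\D\mathsf P=\sum_i\Delta_i\mathsf k,\qquad\int\mathsf P=(1,\dots,1).
\end{equation}
Since $|\kappa'|\le\theta\kappa$ and $|\kappa''|\le\theta^2\kappa$, we have
\[
\mathsf k\le C\theta m_i,\qquad\mathsf k(\cdot\pm e_i)\le C\theta^2m_i,\qquad|\partial_j^2(\nu_i*\mathsf k)|\le\theta^2m_i.
\]
For a small constant $c_0$, it follows that $c\theta^{-2}m\le\mathsf P_j\le2m$ for all $j$, and that $|\nabla\mathsf P|\le C\theta m$.

Write $f^{\rm per}$ for the sum of the integer translates of $f$. For $X\ge0$ with $s:=\min_iX_i$, define the \emph{confinement}
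\[
\Conf_\theta(X,y):=s\,\mathsf P^{\rm per}(y)+\sum_i(X_i-s)\Bigl(\prod_{j\ne i}\kappa_1^{\rm per}(y_j)\Bigr)e_i.
\]
We have $m^{\rm per}(y)=\sum_i\prod_{j\ne i}\kappa^{\rm per}(y_j)$ and $\kappa_1\le C\kappa$. Also, $\kappa^{\rm per}(u)$ is comparable to $\theta e^{-\theta\|u\|}$. Therefore
\begin{equation}\label{eq:confsize}
c\theta^{-2}s\,m^{\rm per}\le\Conf_\theta(X,\cdot)_i\le C|X|\,m^{\rm per},\qquad e^{-d\theta}\le m^{\rm per}(y)\le C\theta^{d-1}e^{-\theta[y]}.
\end{equation}
The sum in the definition of $\Conf_\theta$ vanishes when $[y]\ge1/\theta$. Consequently, for $X\in\K(D)$,
\begin{equation}\label{eq:confcone}
\Conf_\theta(X,y)\in\K(CD\theta^2)\ \text{ for all }y,\qquad\Conf_\theta(X,y)\in\K(C\theta^2)\ \text{ if }[y]\ge1/\theta.
\end{equation}

\subsection{Slowly varying coefficients}

The next lemma performs both operations on a slowly varying field while keeping the equation $\D A=0$ exactly. The error is small relative to the new field, even where that field is exponentially small.

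\begin{lemma}\label{lem:refine}
Fix $b\ge1$ and an integer $n\ge1$. Let $B,X:\R^d\to\K(\Lambda)$ and $G(x,y)$ be Lipschitz and $n\Z^d$-periodic in $x$, where $G(x,\cdot)$ is a layering of $B(x)$. Suppose that $A:=B+X$ satisfies $\D A=0$ and $|A|\ge\vartheta^{1/2}$. Suppose also that, for some small $\gamma\le c$,
\begin{gather*}
\Lambda^{-b}|B|\le G_i\le\Lambda^b|B|,\qquad|\nabla_yG|\le\Lambda^b|B|,\\
|\nabla B|+|\nabla_xG|\le\gamma(|B|+\vartheta),\qquad|\nabla X|\le\gamma(|X|+\vartheta).
\end{gather*}
Put $A^*(x):=G(x,x)+\Conf_\theta(X(x),x)$. Then there is an $n\Z^d$-periodic field $A'$ with $\D A'=0$ and
\[
|A_i'-A_i^*|\le\gamma\Lambda^CA_i^*,\qquad|\nabla A'|\le\Lambda^CA_i^*\qquad\text{for every }i,
\]
where $C$ may depend on $b$. The integrals of $\sum_iA_i'$ and $|A|$ over a period differ by a factor $1+O(\gamma)$.
\end{lemma}

\begin{proof}
{\bf Step 1.} Let $\mathsf T(y):=\prod_jT(y_j)$. For a function $f$, let $f^{(i)}$ be its convolution with $T$ in every variable except the $i$-th. Since $T''$ is the second difference of the Dirac mass,
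\begin{equation}\label{eq:lattice}
\sum_i\Delta_iA_i^{(i)}=(\D A)*\mathsf T=0.
\end{equation}

{\bf Step 2.} Let $f$ be Lipschitz, supported in $[-1,1]^d$, and even in every variable. Put $f_0:=f$ and $f_j:=\kappa(y_j)\int f_{j-1}\,\dd y_j$, so that $f_d=(\int f)\mathsf k$. The function $f_{j-1}-f_j$ is even in $y_j$ and has integral zero in $y_j$. Hence
\[
\mathsf Q_j[f](y):=\int_{|y_j|}^\infty(u-|y_j|)\,(f_{j-1}-f_j)(y_1,\dots,u,\dots,y_d)\,\dd u
\]
satisfies $\partial_j^2\mathsf Q_j[f]=f_{j-1}-f_j$, where $u$ occupies the $j$-th position. Thus $\D\mathsf Q[f]=f-(\int f)\mathsf k$. The field
\[
\Psi^i[f]:=(\mu_i*f)\,e_i-\Delta_i\mathsf Q[f]
\]
therefore has the properties
\begin{equation}\label{eq:Psi}
\D\Psi^i[f]=\Bigl(\int f\Bigr)\Delta_i\mathsf k,\qquad\Psi^i[f]^{\rm per}=\Bigl(\int_0^1f^{\rm per}\,\dd y_i\Bigr)e_i.
\end{equation}
It is linear in $f$, and $|\Psi^i[f]|\le\Lambda^C\|f\|_\infty e^{-|y|}$. The same bound holds for its gradient, with the Lipschitz norm of $f$. For $f=\mathsf k_1$, the functions $f_j$ are products, and we get $|\mathsf Q[\mathsf k_1]|+|\nabla\mathsf Q[\mathsf k_1]|\le C\theta\,\mathsf k$. Hence $|\Psi^i[\mathsf k_1]|+|\nabla\Psi^i[\mathsf k_1]|\le\Lambda^Cm$.

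{\bf Step 3.} For a vector $\xi\ge0$ with $s:=\min_i\xi_i$, and for a layering $g$, put
\[
W[\xi,g]:=s\,\mathsf P+\sum_i(\xi_i-s)\Psi^i[\mathsf k_1]+\sum_i\Psi^i[\mathsf Tg_i].
\]
By \eqref{eq:P}, \eqref{eq:Psi} and $\mathsf T^{\rm per}=1$,
\[
\D W[\xi,g]=\sum_i(\xi_i+\langle g_i\rangle)\Delta_i\mathsf k,\qquad W[\xi,g]^{\rm per}=\Conf_\theta(\xi,\cdot)+g,\qquad\int W[\xi,g]=\xi+\langle g\rangle.
\]
For $z\in\Z^d$, let $\xi^z_i:=X_i^{(i)}(z)$ and $g^z_i:=G_i^{(i)}(z,\cdot)$, where the convolutions act on $x$. Then $\xi_i^z+\langle g_i^z\rangle=A_i^{(i)}(z)$. Define
\[
A'(x):=\sum_{z\in\Z^d}W[\xi^z,g^z](x-z).
\]
Summation by parts and \eqref{eq:lattice} give $\D A'=0$. The integral of $A_i'$ over a period is the sum of $A_i^{(i)}(z)$ over a period. Since $|\nabla A|\le3\gamma|A|$, this proves the last assertion of the lemma.

{\bf Step 4.} We have $A^*(x)=\sum_zW[X(x),G(x,\cdot)](x-z)$. By Gronwall's inequality,
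\begin{align*}
|\xi^z-X(x)|&\le C\gamma e^{|x-z|/2}(|X(x)|+\vartheta),\\
\|g^z-G(x,\cdot)\|_\infty&\le C\gamma e^{|x-z|/2}(|B(x)|+\vartheta).
\end{align*}
Since $\kappa$ decays at the large rate $\theta$, we also have $\sum_ze^{|x-z|/2}m(x-z)\le Cm^{\rm per}(x)$. The bounds in Step 2 now give
\[
\gamma^{-1}|A'-A^*|+|\nabla A'|\le\Lambda^C\bigl(|B|+|X|m^{\rm per}+\vartheta\bigr).
\]
On the other hand, \eqref{eq:confsize} gives
\[
A_i^*\ge\Lambda^{-C}(|B|+|X|m^{\rm per})\ge e^{-CH}\vartheta^{1/2}\ge\vartheta.
\]
The lemma follows.
\end{proof}

\section{Bounding $\Len$ from below}

In this section, we construct two almost disjoint solutions of the adjoint equation and turn them into a slowly homogenizing operator. Set
\[
N:=\bigl\lfloor\tfrac14\Lambda^{d-1}h^{-15d}\bigr\rfloor,\qquad\beta:=e^{-hN/24}.
\]

\begin{proposition}\label{prop:fields}
There are positive Lipschitz fields $A^+,A^-:\T^d\to\K(\Lambda/2)$ such that
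\[
\D A^\pm=0,\qquad\langle|A^\pm|\rangle\ge1,\qquad\min\{|A^+|,|A^-|\}\le\beta^4,\qquad|\nabla A^\pm|\le\Lambda^{CN}|A^\pm|.
\]
\end{proposition}

We build the fields in $N$ rounds, each of which greatly reduces the product $|A^+||A^-|$ at every point. Confining the two fields to disjoint networks has this effect, by \eqref{eq:dual}, but it uses up a factor $h^2$ of ellipticity. We therefore do this only on a set of measure about $\Lambda^{1-d}$. The mildly anisotropic part of each field is first gathered into that set. The strongly anisotropic part is given spare ellipticity there, at a relative cost of about $\Lambda^{1-d}$ elsewhere. This is why about $\Lambda^{d-1}$ rounds are possible.

\begin{proof}[Proof of Proposition~\ref{prop:fields}]
Put $w:=h^{15}/\Lambda$ and $\rho:=h^{-4}$. Let $\chi$ be the nondecreasing function that vanishes on $(-\infty,0]$, satisfies $\chi(s)+\chi(1-s)=1$, and is proportional to $e^{4\Lambda^ds}-1$ on $[0,\frac12]$. Then
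\begin{equation}\label{eq:chi}
|\chi'|\le4\Lambda^d\bigl(\min\{\chi,1-\chi\}+\vartheta^2\bigr).
\end{equation}
The periodic function $g(s):=w^{-1}\chi(1-\|s\|/w)$ is even, has mean one, and vanishes for $\|s\|\ge w$. The proof has six steps.

{\bf Step 1} (the scheme). Both fields start from the constant $(1,\dots,1)$ and undergo a sequence of \emph{moves}. We omit the sign $\pm$ when a statement applies to both. At all times, the field $A$ satisfies $\D A=0$ and is a sum of a bounded number of fields with values in $\K(\Lambda)$, called \emph{components}. The individual components need not solve any equation.

The $t$-th move uses the variable $y=\lambda^tx$, where $\lambda$ is a large integer. A sum $X$ of components, possibly empty, is replaced by $\Conf_\theta(X(x),y)$. Every other component is replaced by a layering of its value at $x$, evaluated at $y$. We call a component \emph{idle} if this layering is constant. The results may be split into new components, whose sum is denoted by $A^*$.

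Lemma~\ref{lem:refine}, applied in the variable $\lambda^tx$, then provides a field $A'$ with $\D A'=0$. We multiply the $i$-th entry of every new component by $A_i'/A_i^*$. This \emph{correction} does not change the set where a component vanishes. We check in Step 6 that the lemma applies with $\lambda=\lceil\Lambda^C\rceil$, and that the correction changes each entry and each ratio of entries by a factor of at most $1+\Lambda^{-d}$. Within a round, we absorb these factors into the constants, except in Step 4.

The moves are grouped into $N$ rounds of bounded length. At the start of each round,
\begin{equation}\label{eq:state}
A^\pm=Y^\pm+Z^\pm,\qquad Y^\pm\in\K(h^{11}),\qquad Z^\pm\in\K(D),\qquad|Z^+||Z^-|\equiv0,
\end{equation}
for a constant $D\in[\Lambda/4,\Lambda/2]$. Initially, $Z^\pm=0$ and $D=\Lambda/4$. We will show that a round
\begin{enumerate}[(a)]
\item restores \eqref{eq:state}, with $D$ multiplied by at most $1+2\Lambda^{1-d}h^{15d}$;
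\item multiplies $|A^+||A^-|$ by at most $\Lambda^Ce^{-h/2}$ at every point.
\end{enumerate}
By (a) and the choice of $N$, the constant $D$ stays below $\Lambda/2$ for $N$ rounds.

{\bf Step 2} (the layout of a round). Let $q:=\lceil1/\eta\rceil$. A \emph{cycle} consists of $d$ \emph{layering moves}, which are assigned the normal directions $k=1,\dots,d$ in turn. A \emph{stage} consists of $d(q+1)$ cycles followed by one \emph{confining move}. A round consists of $\lceil d/\eta\rceil$ stages followed by one \emph{separating move}.

Number the moves that precede the separating move by $j=1,\dots,n$. Let $\zeta(s):=\min\{1,(2-s)_+\}$. To the $j$-th move we attach a function $E_j$ of its variable $y$ and a number $\bar E_j$.
\begin{itemize}
\item For a layering move with normal $k$, put $E_j:=\zeta(\|y_k\|/w)$ and $\bar E_j:=\langle E_j\rangle=3w$. Then $E_j=1$ wherever $g(y_k)>0$.
\item For a confining move, put $E_j^i:=\max_{l\ne i}\zeta(\|y_l\|/2\rho)$ and $E_j:=\min_iE_j^i$. Put $\bar E_j:=\langle E_j^i\rangle\le6d\rho$, which does not depend on $i$. Then $E_j=1$ wherever $[y]\le2\rho$.
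\end{itemize}
Regarding each $E_j$ as a function of $x$, define
\[
\Phi:=\sum_S\prod_{j\in S}E_j+\prod_{j\text{ confining}}E_j,
\]
where $S$ runs over the sets of $d-1$ layering moves of the round. Let $\Phi_j$ be obtained from $\Phi$ by replacing $E_l$ with $\bar E_l$ for all $l>j$, and set $\tau_j:=1+h^3\Phi_j$. Then $1\le\tau_j\le Ch^3$, and
\begin{equation}\label{eq:tau0}
\tau_0\le1+Ch^3\bigl(w^{d-1}+\rho^{d/\eta}\bigr)\le1+\Lambda^{1-d}h^{15d}.
\end{equation}

{\bf Step 3} (the evolution of $Y$). Each stage starts with one \emph{active} component in $\K(h^{11})$, carrying the label $J=\{1,\dots,d\}$. In the first stage, this component is $Y$.

Consider a layering move with normal $k$, and an active component $f$ with label $J$. If $k\notin J$, then $f$ is idle. If $k\in J$, let $\hat f:=\max\{h^{-1}\max_if_i,\ \min_if_i\}$, and replace $f$ by the two active components
\begin{align*}
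f_i'&:=\tfrac12\min\{f_i,\hat f\},& f_i''&:=g(y_k)(f_i-f_i')\qquad(i\ne k),\\
f_k'&:=\bigl(1-\tfrac w2g(y_k)\bigr)f_k,& f_k''&:=\tfrac w2g(y_k)f_k.
\end{align*}
Their sum is a layering of $f$. The label of $f'$ is $J$, and the label of $f''$ is $J\setminus\{k\}$.

There are two ways to stop being active. A component whose label is a singleton is \emph{trapped}, and stays idle until the separating move. A component whose label has not changed during $q$ consecutive complete cycles is \emph{settled}, and stays idle until the next confining move. A label can change at most $d-1$ times, so every component is trapped or settled after $d(q+1)$ cycles.

We claim that all these components satisfy
\begin{equation}\label{eq:labels}
\min_{i\in J}f_i\ge\frac{\max_if_i}{Ch^{11}},\qquad f\in\K(Ch^{11}/w),
\end{equation}
where $C$ at most doubles at each move, apart from the correction. For $f'$, no entry increases, and each entry is at least $\frac12\min\{f_i,\hat f\}$; this gives both bounds. For $f''$, the entries with $i\ne k$ lie between $\frac12gf_i$ and $gf_i$. The entry $k$ is at least $wg\max_if_i/(2Ch^{11})$, because $k\in J$. This proves \eqref{eq:labels}.

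Now follow a component through a cycle in which its label does not change. The label contains two different normals. After the two corresponding moves, every entry is at most the value of $\hat f$ at the start of the cycle. The least entry decreases by at most a constant factor. Thus the cycle maps $\K(D')$ into $\K(C\max\{D'/h,1\})$. Since $h^q\ge\Lambda$, every settled component lies in $\K(C)$.

At the confining move, let $X$ be the sum of the settled components. We replace it by $\Conf_H(X,y)$, which lies in $\K(Ch^{10})$ by \eqref{eq:confcone}. The part $\chi(2-[y]/\rho)\Conf_H(X,y)$ is the active component of the next stage; after the last stage, it is declared trapped. The remaining part is called \emph{depleted}, and stays idle for the rest of the round. It vanishes unless $[y]\ge\rho$. Since $H\rho=h$, its size is at most $\Lambda^Ce^{-h}|X|$ by \eqref{eq:confsize}.

Let $Y_{\rm d}$ and $Y_{\rm t}$ be the sums of the depleted and of the trapped components after move $n$. A trapped component is nonzero only where $d-1$ layering moves have $E_j=1$, or where all confining moves have $E_j=1$. Therefore
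\begin{equation}\label{eq:Y}
Y_{\rm d}\in\K(Ch^{10}),\qquad|Y_{\rm d}|\le\Lambda^Ce^{-h}|Y|,\qquad Y_{\rm t}\in\K(C\Lambda h^{-4}),\qquad Y_{\rm t}=0\ \text{ where }\Phi<1.
\end{equation}

{\bf Step 4} (the evolution of $Z$). During the same moves, we layer $Z$ so that, after move $j$,
\begin{equation}\label{eq:Z}
Z\in\K(D_j),\qquad D_j:=(1+\Lambda^{-d})^jD\,\tau_0/\tau_j.
\end{equation}
Note that $c\Lambda h^{-3}\le D_j\le\Lambda$.

Freeze the variables of the earlier moves, and regard $r:=\tau_j/\tau_{j-1}$ as a function of the new variable $y$. The quantity $\Phi_j$ is affine in $E_j$, with slope in $[0,C]$, and it equals $\Phi_{j-1}$ when $E_j=\bar E_j$. Since $h^3\bar E_j\le C/h$, we have $\frac12\le r\le Ch^3$.

Suppose that \eqref{eq:Z} holds after move $j-1$, and let $s:=\min_iZ_i$. Then $Z$ lies in the cube $[s,D_{j-1}s]^d$. Multilinear interpolation gives
\[
Z=\sum_{I\subset\{1,\dots,d\}}c_IV^I,\qquad c_I\ge0,
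\]
where $V^I$ has the entries $D_{j-1}$ on $I$ and $1$ outside $I$. We layer each $V^I$ separately. If $I$ is empty or full, then $V^I$ is left unchanged. Otherwise, we proceed as follows.
\begin{itemize}
\item At a layering move with normal $k$, the function $r$ depends only on $y_k$ and has mean one. If $k\in I$, multiply the entries outside $I$ by $r$. If $k\notin I$, multiply the entries in $I$ by $r^{-1}/\langle r^{-1}\rangle$.
\item At a confining move, define $r_i$ like $r$, with $E_j^i$ in place of $E_j$. Then $r\le r_i\le Ch^3$, and $r_i$ is independent of $y_i$ and has mean one. Multiply each entry $i\in I$ by $r_i^{-1}/\langle r_i^{-1}\rangle$.
\end{itemize}
The means $\langle r^{-1}\rangle$ and $\langle r_i^{-1}\rangle$ that occur here lie in $[1,2]$, by Jensen's inequality and $r\ge\frac12$. Since $D_{j-1}$ is much larger than $h^3$, the entries in $I$ remain larger than the others. In each case we obtain a layering of $V^I$ with values in $\K(D_{j-1}/r)$. Summing over $I$ and including the correction proves \eqref{eq:Z}. The set where $Z$ vanishes does not change.

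{\bf Step 5} (the separating move). Let $\chi_\Phi:=\chi(2\Phi-1)$ and
\[
X^\pm:=Y_{\rm t}^\pm+\chi_\Phi Z^\pm.
\]
Where $\chi_\Phi>0$, we have $\tau_n\ge h^3/2$. So \eqref{eq:Y} and \eqref{eq:Z} give $X^\pm\in\K(C\Lambda h^{-3})$.

Put $y^+:=y$ and $y^-:=y-y_*$, and replace $X^\pm$ by
\[
\tilde X^\pm:=\Conf_h(X^\pm,y^\pm)\in\K(C\Lambda/h).
\]
All other components are idle. For the second field, we apply Lemma~\ref{lem:refine} on the translated lattice. With $\chi^\pm:=\chi(2-8[y^\pm])$, the components for the next round are the corrections of
\[
Y_{\rm new}^\pm:=Y_{\rm d}^\pm+(1-\chi^\pm)\tilde X^\pm,\qquad Z_{\rm new}^\pm:=(1-\chi_\Phi)Z^\pm+\chi^\pm\tilde X^\pm.
\]

Where $\chi^\pm<1$, we have $[y^\pm]>\frac18$. So \eqref{eq:confcone} and \eqref{eq:Y} give $Y_{\rm new}^\pm\in\K(Ch^{10})$. By \eqref{eq:tau0} and \eqref{eq:Z}, $Z_{\rm new}^\pm$ lies in the cone required in (a).

Where $\chi_\Phi<1$, we have $\Phi<1$, and hence $X^\pm=\chi_\Phi Z^\pm$. Since $|Z^+||Z^-|\equiv0$, it follows that
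\begin{equation}\label{eq:cross}
(1-\chi_\Phi)|Z^+||\tilde X^-|\equiv(1-\chi_\Phi)|Z^-||\tilde X^+|\equiv0.
\end{equation}
Moreover, $\chi^+\chi^-\equiv0$ by \eqref{eq:dual}. Thus $|Z_{\rm new}^+||Z_{\rm new}^-|\equiv0$, and (a) is proved.

For (b), note that every component created in the round is at most $\Lambda^C$ times the size of its field at the start of the round. Expand the product of the two quantities
\[
|Y_{\rm d}^\pm|+(1-\chi_\Phi)|Z^\pm|+|\tilde X^\pm|.
\]
The terms containing $Y_{\rm d}^+$ or $Y_{\rm d}^-$ gain the factor $e^{-h}$, by \eqref{eq:Y}. The other terms containing $Z^+$ or $Z^-$ vanish, by \eqref{eq:cross} and $|Z^+||Z^-|\equiv0$. Finally, \eqref{eq:dual} and \eqref{eq:confsize} give
\[
|\tilde X^+||\tilde X^-|\le\Lambda^Ce^{-h/2}|X^+||X^-|.
\]
This proves (b).

{\bf Step 6} (regularity and conclusion). It remains to justify the uses of Lemma~\ref{lem:refine}. In this step, the constants do not depend on $t$ or $\lambda$.

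Each move multiplies $|A|$ by a factor between $e^{-CH}$ and $\Lambda^C$. There are at most $CN$ moves, and $CNH\le\Lambda^{d-1}$. Hence $\vartheta^{1/2}\le|A|\le\vartheta^{-1/2}$ throughout.

We show by induction that, after the $t$-th move, every component $f$ satisfies
\begin{equation}\label{eq:tame}
|\nabla f|\le\lambda^{t+1/2}(|f|+\vartheta).
\end{equation}
Assume this for $t-1$. By \eqref{eq:chi}, splitting $Z$ with the factor $\chi_\Phi$ preserves the bound up to a constant. By the formulas of Steps 3--5, each new component is, before the correction, a bounded sum of terms $\tilde\chi(y)\,\Theta(f(x),x,y)$ with the following properties.
\begin{itemize}
\item The field $f$ is a sum of old components.
\item The factor $\tilde\chi\in[0,1]$ satisfies $|\nabla\tilde\chi|\le\Lambda^C(\tilde\chi+\vartheta^2)$, by \eqref{eq:chi}.
\item The map $\Theta$ is positively homogeneous of degree one in $f$, and
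\[
|\Theta|\le\Lambda^C|f|,\qquad|f||\nabla_f\Theta|+|\nabla_y\Theta|+\lambda^{1-t}|\nabla_x\Theta|\le\Lambda^C|\Theta|.
\]
The explicit dependence on $x$ comes only from the functions $E_j$ of earlier moves.
\end{itemize}
Also, every layering of a component $f$ has entries between $\Lambda^{-C}|f|$ and $\Lambda^C|f|$, and its gradient in $y$ is at most $\Lambda^C|f|$.

Thus, in the variable $\lambda^tx$, the hypotheses of Lemma~\ref{lem:refine} hold with $b=C$ and $\gamma=\Lambda^C\lambda^{-1/2}$. By the chain rule, each new component $\tilde f$ satisfies $|\nabla\tilde f|\le\Lambda^C\lambda^t(|\tilde f|+\vartheta)$. By the lemma and $A_i^*\ge\vartheta$, the correction factors are $1+O(\Lambda^C\lambda^{-1/2})$ and have gradients at most $\Lambda^C\lambda^t$.

Now fix $\lambda=\lceil\Lambda^{C'}\rceil$ with $C'$ large. This closes the induction \eqref{eq:tame} and gives the bound on the corrections claimed in Step 1. It also ensures that each move changes $\langle|A|\rangle$ by a factor of at most $1+\Lambda^{-d}$.

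After $N$ rounds, we therefore have $\langle|A^\pm|\rangle\ge1$ and $|\nabla A^\pm|\le\Lambda^{CN}|A^\pm|$. By (a), $A^\pm\in\K(\Lambda/2)$. By (b),
\[
|A^+||A^-|\le d^2\bigl(\Lambda^Ce^{-h/2}\bigr)^N\le\beta^8.
\]
The proposition follows.
\end{proof}

\begin{proposition}\label{prop:lower}
There is a diagonal, Lipschitz, $\Z^d$-periodic matrix field $a$, with $I\le a\le d\Lambda I$, such that the following holds. For $F(M,x)=\tr(a(x)M)$, $R=\beta^{-1/4}$ and $\varphi(x)=-\frac12|x|^2$,
\[
\max_{\bar\B_R}|u_\varphi-\varphi|>\tfrac1{10}R^2.
\]
\end{proposition}

\begin{proof}
{\bf Step 1.} With $A^\pm$ from Proposition~\ref{prop:fields}, put
\[
a_0:=\frac{A^++A^-}{|A^+|+|A^-|},\qquad f:=\frac{|A^-|}{|A^+|+|A^-|},\qquad L_0:=\tr(a_0D^2\,\cdot\,).
\]
Then $\tr a_0=1$ and $\frac2{d\Lambda}I\le a_0\le I$. Both $a_0$ and $f$ have Lipschitz constants at most $\Lambda^{CN}$. Moreover,
\begin{equation}\label{eq:almost}
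\bigl|A^\pm-|A^\pm|a_0\bigr|\le2\beta^4,\qquad|A^+|f=|A^-|(1-f)\le\beta^4.
\end{equation}

Let $\psi$ be the periodic solution of
\[
\beta\psi-L_0\psi=\beta f.
\]
By the maximum principle, $0\le\psi\le1$, and so $|L_0\psi|\le\beta$. On balls of radius $\Lambda^{-CN}$, the operator $L_0$ is, after an affine change of variables, a small $C^{1/2}$ perturbation of the Laplacian. The Schauder estimate therefore gives $|D^2\psi|\le\Lambda^{CN}$. This is at most $\beta^{-1}$, because $\log\Lambda=o(h)$.

Since $\D A^+=0$, we have $\langle\tr(A^+D^2\psi)\rangle=0$. By \eqref{eq:almost},
\[
\langle|A^+|\psi\rangle=\langle|A^+|f\rangle+\beta^{-1}\langle|A^+|L_0\psi\rangle\le\beta^4+C\beta^2\le\beta.
\]
In the same way, $\langle|A^-|(1-\psi)\rangle\le\beta$. Hence there are $x^+,x^-\in[0,1]^d$ with $\psi(x^+)\le\beta$ and $\psi(x^-)\ge1-\beta$.

{\bf Step 2.} Define $a:=d\Lambda\,a_0/(1+\psi)$, so that $I\le a\le d\Lambda I$. Let $(\xi_t)$ be the diffusion with generator $L_0$, and let $\sigma$ be its exit time from $\B_R$. Since $\tr a_0=1$, we have
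\[
E_x\sigma=v_0(x):=\tfrac12(R^2-|x|^2),\qquad E_x\sigma^2\le\tfrac12R^4.
\]
The solution of \eqref{eq:dirichlet} satisfies
\[
u_\varphi-\varphi=bv-v_0,\qquad b:=-\frac{\bar F(-I)}{d\Lambda}>0,\qquad v(x):=E_x\int_0^\sigma\bigl(1+\psi(\xi_t)\bigr)\,\dd t.
\]
Since $|L_0\psi|\le\beta$, we have $E_x\psi(\xi_t)\le\psi(x)+\beta t$. Thus, for every $t_0>0$,
\begin{equation}\label{eq:occupation}
E_x\int_0^\sigma\psi(\xi_t)\,\dd t\le t_0\psi(x)+\beta t_0^2+\frac{R^4}{2t_0}.
\end{equation}
The same bound holds for $1-\psi$.

Take $t_0=100R^2$, and recall that $\beta R^4=1$. For $x\in\B_{R/10}$, we have $0.495R^2\le v_0(x)\le0.5R^2$, and \eqref{eq:occupation} gives
\[
v(x)\le0.51R^2\ \text{ if }\psi(x)\le10^{-5},\qquad v(x)\ge0.98R^2\ \text{ if }\psi(x)\ge1-10^{-5}.
\]
If $|u_\varphi-\varphi|\le\frac1{10}R^2$ at a point of the first kind, then $b\ge0.77$. If this bound holds at a point of the second kind, then $b\le0.62$. So it fails at all points of one of the two kinds. Both kinds exist by Step 1.
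\end{proof}

\begin{remark}\label{rem:L1}
Both kinds of points occupy a fraction at least $c\Lambda^{-d}$ of $\B_{R/10}$. Indeed, \eqref{eq:occupation} with $t_0=R^{5/2}$ shows that the diffusion started at $x^+$ spends an expected time at least $R^2/4$ in $\{\psi\le10^{-5}\}$ before $\sigma$. By the ABP estimate for $L_0$, this periodic set has density at least $c\Lambda^{-d}$. The other set is treated in the same way. Hence the average of $|u_\varphi-\varphi|$ over $\B_R$ is at least $c\Lambda^{-d}R^2$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bounds in (i) and (ii) follow from Proposition~\ref{prop:upper} and the values of $K$ in Lemma~\ref{lem:separation}.

For the lower bound, the operator of Proposition~\ref{prop:lower} satisfies (A1)--(A3) with ellipticity ratio $d\Lambda$. Its error $\Err(\beta^{-1/4})$ exceeds $\frac1{10}$ with probability one. Therefore
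\[
\log\Len(d,d\Lambda,\delta)\ge\frac{hN}{96}\ge\Lambda^{d-1-15d\eta}
\]
for all large $\Lambda$. Replacing $\Lambda$ by $\Lambda/d$ and choosing $\eta<\varepsilon/(30d)$ completes the proof.
\end{proof}

\end{document}
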